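# Canonical bases for the Hall algebra of a preprojective algebra, and the commuting scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every quiver we construct a dual canonical basis of the $K$-theoretic Hall algebra of its preprojective algebra. Inside the shuffle algebra the basis is characterized by a condition of Kazhdan–Lusztig type. Its Kazhdan–Lusztig coefficients and its structure constants are positive.

The basis comes from the simple objects of a $t$-structure on coherent sheaves on the zero fibre of the moment map. We prove that these objects have no higher extensions, for any cotangent representation of a reductive group. For the adjoint representation we also show that the structure sheaf splits off a Hall product. As an application, the commuting scheme is reduced, normal and Cohen–Macaulay.

## 1. Introduction

Lusztig's perverse sheaves on the representation spaces of a quiver $Q$ give a canonical basis in half of the quantum group of $Q$ [L2]. Passing from $Q$ to its preprojective algebra replaces the Lie algebra of $Q$ by its loop algebra. Yang and Zhao [YZ] defined the corresponding Hall algebra for any oriented cohomology theory and mapped it to a shuffle algebra. In $K$-theory one obtains half of a quantum loop algebra [VV]. Guided by Leclerc's work on quantum shuffles [Le], they expected the shuffle description of the Yangian to lead to a dual canonical basis.

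Canonical bases of such loop algebras have been constructed when there is a second model, in terms of constructible sheaves:

1. For $Q$ of finite type one has Lusztig's basis of the quantum affine algebra. For $A_1$ it is related to coherent sheaves in [FF, SVV].
2. For star-shaped quivers and the Jordan quiver, Schiffmann uses the moduli of sheaves on a curve [S1, S2].

No such model is known for a general quiver. Our main goal is to construct the basis for **every** quiver, in $K$-theory, directly from the preprojective algebra.

### 1.1. The canonical basis

Let $Q=(I,H)$ be a finite quiver, with loops and multiple arrows allowed. Let $\mu_v$ be the moment map of $G_v=\prod_i GL_{v^i}$ acting on $T^*\mathrm{Rep}(Q,v)$. Write $-q$ and $t$ for the two basic characters of $T=\mathbb G_m^2$. This torus acts on $\mathrm{Rep}(Q,v)$ by $-qt$ and on the dual space by $-qt^{-1}$. Push-forward gives a map
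$$\Theta:\ \mathcal P_v=K^{G_v\times T}(\mu_v^{-1}(0))\longrightarrow \mathcal{SH}_v=\mathbb Z[q^{\pm1},t^{\pm1}][(z^i_a)^{\pm1}]^{\mathfrak S_v}.$$
The shuffle product of $f_1(z')\in\mathcal{SH}_{v_1}$ and $f_2(z'')\in\mathcal{SH}_{v_2}$ is
$$f_1*f_2=\sum_{\sigma\in \mathrm{Sh}(v_1,v_2)}\sigma\Bigg(f_1f_2\prod_{i,a,b}\frac{1-q^2z'^{\,i}_a/z''^{\,i}_b}{1-z'^{\,i}_a/z''^{\,i}_b}\prod_{h:i\to j}\ \prod_{a,b}\Big(1+qt\frac{z''^{\,j}_b}{z'^{\,i}_a}\Big)\prod_{a,b}\Big(1+\frac qt\,\frac{z''^{\,i}_b}{z'^{\,j}_a}\Big)\Bigg).\tag{1.1}$$
The kernel differs from that of [YZ] by the sign $(-1)^{v_1\cdot v_2}$ and a monomial in $q$, $t$ and the determinants. With this twist, $\Theta$ is the algebra homomorphism of [YZ].

Let $\lambda=(\lambda^i_1\ge\dots\ge\lambda^i_{v^i})_{i\in I}$ be a dominant weight, and let $\delta_\lambda$ count the triples $(i,a,b)$ with $\lambda^i_a>\lambda^i_b$. Put $|v|=\sum_i v^i$ and
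$$E_\lambda=q^{-\delta_\lambda}(1-q^2)^{|v|}\sum_{w\in\mathfrak S_v}w\Big(z^\lambda\prod_{i,\ a<b}\frac{1-q^2z^i_a/z^i_b}{1-z^i_a/z^i_b}\Big)\cdot\prod_{h:i\to j}\prod_{a,b}\Big(1+qt\frac{z^j_b}{z^i_a}\Big).$$
Define the bar involution by
$$\bar f=(-1)^{|v|}\,q^{\sum_i v^i(v^i+1)}\,f|_{q\mapsto q^{-1}}.$$
Let $\mathcal L_v$ be the set of series $\sum_{k\ge0}t^kf_k$ in which each $f_k$ is a finite $\mathbb Z[q]$-combination of the $E_\mu$.

**Theorem A** (Theorem 4.3). *Let $Q$ be any quiver.*

1. *There is a unique bar-invariant element $C_\lambda\in E_\lambda+q\mathcal L_v$. It is a polynomial in $t$, and $E_\lambda-C_\lambda$ is a finite combination of the $C_\mu$ with coefficients in $q\,\mathbb N[q,t]$.*
2. *The $C_\lambda$ lie in $\Theta(\mathcal P_v)$. The map $\Theta$ identifies $\mathbb Q(q)\otimes\mathcal P_v$ with the free $\mathbb Q(q)[t^{\pm1}]$-module that they span.*
3. *Each product $C_\lambda*C_\mu$ is a finite combination of basis elements with coefficients in $\mathbb N[q^{\pm1},t^{\pm1}]$.*

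Multiplication by a determinant permutes the $C_\lambda$. So (3) also holds for the untwisted product, up to the sign $(-1)^{v_1\cdot v_2}$. We do not prove a comparison with the bases in the two cases recalled above.

### 1.2. Categorification and purity

Let $G$ be a connected complex reductive group, $N$ a representation of $G$, and $Z$ the derived zero fibre of the moment map on $T^*N$. Let $D^b_{\rm nil}(Z)\subset D^b\mathrm{Coh}^{G\times T}(Z)$ consist of the complexes with nilpotent singular support [AG].

**Theorem B** (Theorem 4.4). *The category $D^b_{\rm nil}(Z)$ has a bounded $t$-structure whose heart has finite length. Up to twist and shift, the simple objects are complexes $\mathcal E_\lambda$ indexed by the dominant weights of $G$.*

1. *For a quiver, $\Theta[\mathcal E_\lambda]=C_\lambda$ up to a unit depending only on $v$, and (1.1) is induced by an exact bifunctor on the hearts.*
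2. *We have $\mathrm{Ext}^i_{Z/G}(\mathcal E_\lambda,\mathcal E_\mu)=0$ for $i>0$. The remaining Ext groups lie in non-negative polynomial degree. Their part of degree zero is $\mathbb C\cdot\mathrm{id}$ if $\lambda=\mu$, and vanishes otherwise.*
3. *The objects $V\otimes\mathcal O_Z$ with $V$ irreducible occur among the $\mathcal E_\lambda$, up to a character of $T$. Where the moment map is smooth, each $\mathcal E_\lambda$ is a vector bundle, possibly zero.*

Koszul duality turns sheaves on $Z$ into Clifford modules over the Lie algebra $\mathfrak g$, and we impose the perverse coherent $t$-structure there. The idea of combining Koszul duality with perverse coherent sheaves is due to Cautis and Williams [CW], who used it for Coulomb branches. Hall algebras with a nilpotent support condition on $\mathfrak g$ are studied by Jindal and Neguț [JN].

The main step is a purity theorem for simple Clifford modules (Theorem 3.3). For $N=0$ the results are due to Bezrukavnikov [B1, B2]; see also [AH]. We deduce the general case from his equivalence and a weight estimate for nearby cycles in several variables, proved in Appendix A. That estimate is modelled on the purity theorem of [CKS, KK], and its use here was suggested by the factorizable sheaves of [BFS].

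### 1.3. The commuting scheme

For the Jordan quiver, $\mu_n^{-1}(0)$ is the scheme of pairs of commuting matrices. Here the canonical object $\mathcal O_Z$ is a direct summand of an $n$-fold Hall product. The analogous statement holds for every $G$.

**Theorem C** (Theorem 5.2). *For any complex reductive Lie algebra $\mathfrak g$, the scheme $\{(x,y)\in\mathfrak g^2:[x,y]=0\}$ is reduced, normal and Cohen–Macaulay. Every Koszul homology module of its defining equations is zero or maximal Cohen–Macaulay.*

The first assertion is an old conjecture. Ginzburg [Gi] proved that the normalization is Cohen–Macaulay, and Li, Nadler and Yun [LNY] proved that the ring of invariant functions is reduced. Charbonnel [Ch] has announced a proof by a different method.

Our proof is a short deduction from Ginzburg's theorem and does not use Theorems A and B. A similar splitting appears in coherent Springer theory [BCHN]. I know of no earlier account of this deduction.

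### Summary

The objects of §§2–4 correspond as follows.

| | on the nilpotent cone | Clifford module | character |
|---|---|---|---|
| standard | $A_\lambda$ | $\Delta(A_\lambda)$ | $E_\lambda$ |
| simple | $M_\lambda$ | $L_\lambda$ | $C_\lambda$ |

## 2. Perverse coherent sheaves on the nilpotent cone

In this section we recall Bezrukavnikov's results and extract the weight estimates that we need.

### 2.1. Notation

Let $G$ have rank $r$, Weyl group $W$ and $\nu$ positive roots. Let $B$ be the Borel subgroup of the positive roots, and $\mathfrak n$ the nilradical of its Lie algebra. Put $S=\mathbb C[\mathfrak g]$, with linear functions in degree 2. Homogeneous generators $c_1,\dots,c_r$ of $S^G$ cut out the nilpotent cone $\mathcal N$.

All modules are finitely generated and $G$-equivariant. They have two gradings, called *degree* and *height*, and $S$ has height zero. The functor $\langle n\rangle$ raises degree by $n$. The character of a complex $M$ is
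$$\operatorname{ch}M=[M\otimes^L_S\mathbb C]\in R(G)[q^{\pm1},t^{\pm1}],$$
where $q$ records degree and $t$ records height. For a representation $V$, the action of $\mathfrak g$ on $V$ defines a natural map $\phi_V:V\otimes M\langle2\rangle\to V\otimes M$.

Put $\mathbb D=R\mathrm{Hom}_S(-,S)[r]\langle 2\nu+2r\rangle$, so that $\mathbb D\mathcal O_{\mathcal N}=\mathcal O_{\mathcal N}$. We apply $\mathbb D$ to each height separately and leave the height unchanged. Let $\overline M$ be the twist of $\mathbb DM$ by a Chevalley involution. Then
$$\operatorname{ch}\overline M=\overline{\operatorname{ch}M},\qquad\text{where}\quad \bar f=(-1)^rq^{2\nu+2r}f|_{q\mapsto q^{-1}}.$$

We use the following facts from [B1]; see also [Ac].

The complexes on $\mathcal N$ with $\operatorname{codim}_{\mathcal N}\operatorname{supp}H^i\ge2i$ for all $i$ form the non-positive part of a bounded $t$-structure. Its heart, the category of perverse coherent sheaves, has finite length. It contains $\mathcal O_{\mathcal N}$ and is stable under $\mathbb D$ and $V\otimes-$.

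For dominant $\lambda$, let $\delta_\lambda$ be the number of positive roots not orthogonal to $\lambda$. Let $A_\lambda\langle\delta_\lambda\rangle$ be the derived push-forward to $\mathcal N$ of the line bundle on $G\times_B\mathfrak n$ with fibre of weight $\lambda$. Then $A_\lambda$ is perverse and has a simple head $M_\lambda$. Its other composition factors are shifts of $M_\mu$ with $\mu<\lambda$. Up to shifts of degree and height, the $M_\lambda$ are all the simple objects, without repetition.

### 2.2. Weights

Let $\mathrm{Fl}$ be the affine flag variety of the Langlands dual group over a finite field. Identify $\mathbb C$ with $\overline{\mathbb Q}_\ell$, and fix a square root of the Tate twist. Let $\mathcal Z(V)$ be Gaitsgory's central sheaf [Ga]. Convolution with $\mathcal Z(V)$ is exact. By Gabber's theorem [BB, 5.1.2], its weight filtration is its monodromy filtration centred at zero.

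**Theorem 2.1** ([AB], [B2, Theorems 1, 2 and §2.3]). *The assignment $V\otimes\mathcal O_{\mathcal N}\mapsto\mathcal Z(V)$ is a monoidal functor taking $\phi_V$ to the logarithm of monodromy. It extends to an equivalence $\Xi$ from ungraded perverse coherent sheaves to a Serre quotient $\mathsf Q$ of the category of Iwahori-equivariant perverse sheaves on $\mathrm{Fl}$ over the algebraic closure. This equivalence intertwines $V\otimes-$ with $\mathcal Z(V)*-$, compatibly with $\phi_V$ and monodromy.*

These references treat simple groups. The proofs are the same for reductive groups; compare [AR].

On $V^{\otimes k}\otimes M$, let $\phi_j$ denote $\phi_V$ acting through the $j$-th factor. For $J\subset[k]=\{1,\dots,k\}$ put $\phi_J=\prod_{j\in J}\phi_j$. Define a subquotient of $V^{\otimes k}\otimes M$ by
$$Q_k(V,M)=\ker\phi_{[k]}\Big/\sum_{j=1}^k\ker\phi_{[k]\setminus\{j\}}.$$

**Proposition 2.2.** *There is an integer-valued function $\deg$ on simple perverse coherent sheaves, independent of height, with $\deg M\langle n\rangle=\deg M+n$, such that:*

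1. *if $\mathrm{Ext}^1(M,M')\ne0$, then $\deg M'>\deg M$;*
2. *$\deg\mathbb DM=\deg\overline M=-\deg M$;*
3. *every composition factor of $Q_k(V,M)$ has degree at least $\deg M-k+1$.*

*Proof.* We first lift $\Xi$ to a functor from graded objects to mixed ones. Let $\mathsf Q^{\rm mix}$ be the quotient of the category of mixed equivariant perverse sheaves by those which vanish in $\mathsf Q$.

Send $V\otimes\mathcal O_{\mathcal N}\langle n\rangle$ to $\mathcal Z(V)(n/2)$. A morphism between graded free sheaves is built from maps of representations and the maps $\phi_V$. Its image therefore commutes with Frobenius.

A perverse object $M$ is represented by a bounded above complex $F^\bullet$ of graded free sheaves. The terms are perverse, and $M=H^0(F^\bullet)$ in the perverse heart. Define $\Xi^{\rm mix}(M)$ to be $H^0$ of the image of $F^\bullet$ in $\mathsf Q^{\rm mix}$. This functor lifts $\Xi$, so it is exact. It is compatible with $V\otimes-$ and $\phi_V$.

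If $M$ is simple, then $\Xi^{\rm mix}(M)$ is represented by a simple perverse sheaf, which is pure. Let $\deg M$ be minus its weight.

For (1), consider an extension with $\deg M'\le\deg M$. If the inequality is strict, the weight filtration splits its image. If the degrees agree, the image is pure, hence geometrically semisimple [BBD, 5.3.8]. In both cases the ungraded extension splits, and so does the graded one.

For (2), the resolution $F^\bullet$ shows that every simple object occurs, up to shift, in some $V\otimes\mathcal O_{\mathcal N}$. There its degree is determined by its position in the monodromy filtration of $\phi_V$. The Chevalley involution preserves these filtrations, and $\mathbb D$ reverses them.

Finally, (3) follows from Theorem A.1 and the exactness of $\Xi^{\rm mix}$. ∎

**Lemma 2.3.** *We have $\overline{M_\lambda}\cong M_\lambda$ and $\deg M_\lambda=0$. The characters $\operatorname{ch}M_\lambda$ are linearly independent.*

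*Proof.* The Koszul resolution of $G\times_B\mathfrak n$ in $G/B\times\mathfrak g$ gives
$$\operatorname{ch}A_\lambda=q^{-\delta_\lambda}(1-q^2)^r\sum_{w\in W}w\Big(e^\lambda\prod_{\alpha>0}\frac{1-q^2e^\alpha}{1-e^\alpha}\Big)=q^{\delta_\lambda}(1-q^2)^rW_\lambda(q^2)\,P_\lambda(q^{-2}).$$
Here $P_\lambda$ is the Hall–Littlewood polynomial and $W_\lambda$ is the Poincaré polynomial of the stabilizer of $\lambda$. Thus $\operatorname{ch}M_\lambda$ is $q^{\delta_\lambda}(1-q^2)^rW_\lambda(q^2)$ times the irreducible character of highest weight $\lambda$, plus lower terms. This proves independence.

The leading coefficient is bar-invariant, since $W_\lambda$ is palindromic of degree $\nu-\delta_\lambda$. So the simple object $\overline{M_\lambda}$ is $M_\lambda$. Now apply Proposition 2.2(2). ∎

### 2.3. Passing from $\mathcal N$ to $\mathfrak g$

Let $\mathsf D_0$ be the category of bounded complexes of $S$-modules whose cohomology is set-theoretically supported on $\mathcal N$. It is generated by the push-forwards of simple perverse objects under $\iota:\mathcal N\to\mathfrak g$.

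The complex $\iota^*\iota_*M$ is filtered by the objects $\Lambda^j(\bigoplus_i\mathbb Cc_i)\otimes M[j]$. Hence, for simple $M$ and $M'$, negative Ext groups over $S$ vanish and the Hom groups are unchanged. There is also an exact sequence
$$0\to \mathrm{Ext}^1_{\mathcal N}(M,M')\to \mathrm{Ext}^1_S(M,M')\to\bigoplus_i\mathrm{Hom}(M\langle\deg c_i\rangle,M').$$

It follows that the extension closure $\mathsf P$ of these objects is the heart of a bounded $t$-structure on $\mathsf D_0$, with the same simple objects. It is stable under $\mathbb D$ and $V\otimes-$, and Proposition 2.2 remains true in $\mathsf P$.

## 3. Clifford modules

In this section we construct the $t$-structure and prove purity.

### 3.1. Koszul duality

Put $\mathbb V=N\oplus N^*$. Let $U$ be the Clifford algebra of $\mathbb V$ over $S$ for the quadratic form
$$\omega\big((n,\xi),\phi\big)=\langle\xi,\phi n\rangle,\qquad \phi\in\mathfrak g.$$
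The generators $N$ and $N^*$ have degree 1 and heights $1$ and $-1$, respectively. As an equivariant $S$-module, $U\cong\Lambda\mathbb V\otimes S$.

The following is a form of Koszul duality for quadrics [Ka].

**Proposition 3.1.** *There is an equivalence $\mathsf K:D^b(U\text{-mod})\to D^b\mathrm{Coh}^{G\times T}(Z)$ with these properties.*

1. *It sends a representation $V$ of $G$, viewed as a module through $U\to\mathbb C$, to $V\otimes\mathcal O_Z$.*
2. *It turns $\langle1\rangle[1]$ and the shift of height into the twists by the basic characters of $T$.*
3. *We have $\Theta[\mathsf KX]=\epsilon\operatorname{ch}X$, for a unit $\epsilon=\pm q^n$ independent of $X$.*

*Proof.* By [Is] and [To, §2.3], the target is the category of graded equivariant matrix factorizations of $\omega$ on $\mathbb V\times\mathfrak g$. Under this equivalence, restriction to $\phi=0$ is push-forward from $Z$ to $\mathbb V$. Up to shift and twist, $\mathcal O_Z$ corresponds to the structure sheaf of $\{\phi=0\}$.

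Every object of $D^b(U\text{-mod})$ is represented by a bounded complex $X$ of $S$-free modules, because $S$ has finite global dimension. Choose a basis $\psi_a$ of $\mathbb V$ with dual coordinates $x_a$, and give the $x_a$ cohomological degree 1. Then $X\otimes\mathbb C[\mathbb V]$ with the operator $d_X\pm\sum x_a\psi_a$ is a factorization of $\omega$.

The Hom complex of two such factorizations is $\mathrm{Hom}_S(X,Y)\otimes\mathbb C[\mathbb V]$. This complex also computes $R\mathrm{Hom}_U(X,Y)$, by the Koszul resolution $U\otimes \mathrm{Sym}(\mathbb V)\otimes X\to X$. So the functor is fully faithful.

Conversely, let $P$ be a factorization. With its twisted differential, $\mathrm{Hom}_S(U,P)$ is a bounded below complex of $S$-free $U$-modules of finite rank. Evaluation at $1$ gives a quasi-isomorphism from it to $P|_{x=0}$. A high truncation $X$ is still $S$-free, and the evaluation map $X\otimes\mathbb C[\mathbb V]\to P$ is a quasi-isomorphism along $x=0$. By the graded Nakayama lemma it is a homotopy equivalence.

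We normalize the composite equivalence by a shift and a twist so that (1) holds. Property (2) is the change of grading which moves the $x_a$ to cohomological degree zero. Property (3) follows by restricting to the origin of $\mathbb V\times\mathfrak g$. ∎

By (2), the part of polynomial degree $m$ in an Ext group is
$$\mathrm{Ext}^i_{Z/G}(\mathsf KX,\mathsf KY)_m=\bigoplus\mathrm{Hom}\big(X,Y\langle m\rangle[m+i]\big),\tag{3.1}$$
where the sum runs over the height shifts of $Y$.

Let $\mathsf D\subset D^b(U\text{-mod})$ consist of the complexes lying in $\mathsf D_0$ as $S$-modules. Singular support on $Z$ is the support of the factorization [To, §2.3], so $\mathsf K(\mathsf D)=D^b_{\rm nil}(Z)$.

### 3.2. Simple objects

With the standard enhancements, $\mathsf D$ is the category of modules in $\mathsf D_0$ over the monad $U\otimes_S-$. This monad is $t$-exact, since $U\cong\Lambda\mathbb V\otimes S$. So truncation lifts to modules, and $\mathsf D$ has a bounded $t$-structure for which the forgetful functor is exact.

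Its heart $\mathsf A$ is the category of $U$-modules in $\mathsf P$. An object is a finite sum $X=\bigoplus X_k$ over heights, with maps
$$N\otimes X_k\langle1\rangle\to X_{k+1},\qquad N^*\otimes X_k\langle1\rangle\to X_{k-1}$$
satisfying the Clifford relations. In particular, $\mathsf A$ has finite length.

For $M\in\mathsf P$ of height zero, let $N$ and $N^*$ act on $M$ by zero, and put
$$\Delta(M)=U\otimes_{S\otimes\Lambda N^*}M,\qquad \nabla(M)=\mathrm{Hom}_{S\otimes\Lambda N}(U,M).$$
Both objects live in heights $k\ge0$. The identity of $M$ extends to a map $\Delta(M)\to\nabla(M)$. Commuting $k$ elements of $N^*$ past $k$ elements of $N$ shows that its component of height $k$ is
$$\pm\Lambda^k\phi_N:\ \Lambda^kN\otimes M\langle k\rangle\longrightarrow\Lambda^kN\otimes M\langle-k\rangle.\tag{3.2}$$
Let $L(M)$ be its image and $R(M)$ its kernel. We use the same notation when $M$ has some other height.

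**Lemma 3.2.** *The map $M\mapsto L(M)$ is a bijection from the simple objects of $\mathsf P$ to those of $\mathsf A$.*

*Proof.* Let $M$ be simple. It generates $\Delta(M)$, so a proper subobject has no component in the height of $M$. By adjunction, such a subobject maps to zero in $\nabla(M)$. Hence $L(M)$ is the unique simple quotient of $\Delta(M)$, and its lowest component is $M$.

Conversely, a simple subobject $M$ of the lowest component of a simple object $L$ gives a nonzero map $\Delta(M)\to L$. ∎

Put $\deg L(M)=\deg M$ and $L_\lambda=L(M_\lambda)$.

### 3.3. Purity

**Theorem 3.3.** *If $L,L'\in\mathsf A$ are simple and $\mathrm{Ext}^1(L,L')\ne0$, then $\deg L'>\deg L$.*

*Proof.* Let $0\to L(M')\to X\to L(M)\to0$ be non-split, with $M$ in height 0 and $M'$ in height $k$.

*Case $k=0$.* A splitting of $X_0$ would give a map $\Delta(M)\to X$ whose image does not contain $M'$. That image would be a complement to $L(M')$. So $X_0$ is non-split, and Proposition 2.2(1) applies.

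*Case $k>0$.* Now $X_0=M$, and we obtain a map $\Delta(M)\to X$. It is surjective because $X$ is non-split. Hence $R=R(M)$ maps onto $L(M')$. The latter vanishes below height $k$, so $M'$ is a quotient of $R_k/N\cdot R_{k-1}$.

By (3.2), $R_k\langle-k\rangle$ is the sign component of $\ker\phi_{[k]}\subset N^{\otimes k}\otimes M$. The subobject $(N\cdot R_{k-1})\langle -k\rangle$ is the antisymmetrization of $\ker(\phi_2\cdots\phi_k)$. This is the sign component of $\sum_j\ker\phi_{[k]\setminus\{j\}}$. Thus $R_k/N\cdot R_{k-1}$ is a direct summand of $Q_k(N,M)\langle k\rangle$. Proposition 2.2(3) gives $\deg M'\ge\deg M+1$.

*Case $k<0$.* Apply $\mathbb D$ to each height, transpose the two action maps, and change the sign of one of them. This is an anti-equivalence from $\mathsf A$ to the corresponding category for $N^*$. It sends $L(M)$ to $L(\mathbb DM)$.

The previous case applies to the dual extension and gives $\deg\mathbb DM>\deg\mathbb DM'$. Now use Proposition 2.2(2). ∎

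### 3.4. Higher extensions

**Proposition 3.4.** *If $L,L'\in\mathsf A$ are simple and $\mathrm{Hom}_{\mathsf D}(L,L'[k])\ne0$, then $\deg L'\ge\deg L+k$, provided $k\geq 1$.*

*Proof.* We first show that every morphism $f:X\to Y[k]$ between objects of $\mathsf A$ lies in the image of the realization functor $\mathrm{real}:D^b(\mathsf A)\to\mathsf D$.

Put $S_n=S/(c_1^n,\dots,c_r^n)$. If a $U$-module $F$ is free over $S$, then $F\otimes_SS_n$ is filtered, as an $S$-module, by free sheaves on $\mathcal N$. So it belongs to $\mathsf A$. Applying this termwise gives functors
$$\rho_n:D^b(U\text{-mod})\to D^b(\mathsf A),\qquad \mathrm{real}\circ\rho_n\cong-\otimes^L_SS_n,$$
with transition maps $\rho_m\to\rho_n$ for $m\ge n$.

For $X\in\mathsf A$, the cohomology of $\rho_nX$ is the Koszul homology of the $c_i^n$ on $X$. The $c_i$ act nilpotently. So for large $n$ there is a truncation map $e_n:\rho_nX\to H^0(\rho_nX)=X$, and $\rho_{2n}X\to\rho_nX$ vanishes on negative cohomology.

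Composing $r$ such transition maps kills the whole negative truncation. Therefore, for $m\gg n$, the transition map factors as $s\circ e_m$, with $s:X\to\rho_nX$ in $D^b(\mathsf A)$.

Let $\eta_n:X\to X\otimes^L_SS_n$ be the natural map. Since $\mathrm{real}(e_m)\eta_m=\mathrm{id}$, we get $\mathrm{real}(s)=\eta_n$. Naturality of $\eta_n$ now gives
$$f=\mathrm{real}\big(e_n[k]\circ\rho_n(f)\circ s\big).$$

It remains to treat Yoneda classes, by induction on $k$. The case $k=1$ is Theorem 3.3. For $k>1$, write a class as $L\to X[1]\to L'[k]$ with $X\in\mathsf A$.

By Theorem 3.3, $X$ has a subobject $X'$ with all degrees greater than $\deg L$, such that $X/X'$ has all degrees at most $\deg L$. Then $\mathrm{Ext}^1(L,X/X')=0$, so the class factors through $X'[1]$. Apply the induction hypothesis to the composition factors of $X'$. ∎

## 4. The canonical basis

### 4.1. The Kazhdan–Lusztig property

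For arbitrary $(G,N)$ put
$$C_\lambda=\operatorname{ch}L_\lambda,\qquad E_\lambda=\operatorname{ch}\Delta(A_\lambda)=\operatorname{ch}A_\lambda\cdot\prod_\beta(1+qte^\beta),$$
where $\beta$ runs over the weights of $N$. For a quiver, $E_\lambda$ is the element of §1.1. Define the lattice $\mathcal L$ as there.

**Proposition 4.1.** *The $C_\lambda$ are bar-invariant and linearly independent over $\mathbb Z[q^{\pm1},t^{\pm1}]$. The difference $E_\lambda-C_\lambda$ is a finite $q\,\mathbb N[q,t]$-combination of the $C_\mu$. Moreover, $C_\lambda$ is the only bar-invariant element of $E_\lambda+q\mathcal L$.*

*Proof.* Since $C_\lambda|_{t=0}=\operatorname{ch}M_\lambda$, independence follows from Lemma 2.3. For $M=M_\lambda$, the functor $X\mapsto\overline X$ takes the morphism (3.2) to itself up to sign. Its image is therefore self-dual, and $\overline{C_\lambda}=C_\lambda$.

A simple quotient of $\Delta(A_\lambda)$ has as its lowest component a quotient of $A_\lambda$. So $\Delta(A_\lambda)$ has simple head $L_\lambda$. Theorem 3.3, applied along the radical filtration, shows that all other composition factors have positive degree. Their heights are non-negative. This proves the second assertion.

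The other factors of height zero are indexed by $\mu<\lambda$. Hence the transition matrix can be inverted $t$-adically, and $\mathcal L$ is also the completed $\mathbb Z[q,t]$-span of the $C_\mu$. Thus $C_\lambda\in E_\lambda+q\mathcal L$. A bar-invariant element of $q\mathcal L$ has bar-invariant coefficients in $q\mathbb Z[q]$, so it is zero. ∎

### 4.2. Hall multiplication

A cocharacter of $G$ defines a parabolic subgroup $P$, with Levi quotient $G'$ and nilradical $\mathfrak u\subset\mathfrak p$. It also defines subspaces $\mathbb V^0\subset\mathbb V^{\ge0}\subset\mathbb V$. Let $U'$, $\mathsf A'$ be the algebra and the heart attached to $(G',N^0)$.

Let $U_P\subset U|_{\mathfrak p}$ be generated by $\mathbb C[\mathfrak p]$ and $\mathbb V^{\ge0}$. On $\mathbb V^{\ge0}\times\mathfrak p$ the function $\omega$ is pulled back from $\mathbb V^0\times\mathfrak g'$. So the pull-back $X_{\mathfrak p}$ of a $U'$-module $X$ along $\mathfrak p\to\mathfrak g'$ is a $U_P$-module. Define
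$$\mathrm{Ind}\,X=R\Gamma\big(G/P,\ U|_{\mathfrak p}\otimes_{U_P}X_{\mathfrak p}\big).$$

**Proposition 4.2.** *The functor $\mathrm{Ind}$ maps $\mathsf A'$ to $\mathsf A$, and is therefore exact.*

*Proof.* As a sheaf on $\mathfrak p$, the module $U|_{\mathfrak p}\otimes_{U_P}X_{\mathfrak p}$ is filtered with associated graded $\Lambda(\mathbb V/\mathbb V^{\ge0})\otimes X_{\mathfrak p}$. Refine the filtration so that $P$ acts on the exterior factors through $G'$.

It then suffices to treat a simple perverse sheaf $M$ on the nilpotent cone of $G'$. We must show that $p_*M_{\mathfrak p}$ is perverse, where $p:G\times_P\mathfrak p\to\mathfrak g$.

Let $O$ and $O'$ be nilpotent orbits of $G$ and $G'$, and let $e\in O$. By [L1, Proposition 1.2],
$$\dim\{gP:\ g^{-1}e\in O'+\mathfrak u\}\le\tfrac12(\operatorname{codim}O-\operatorname{codim}O'),$$
with codimensions taken in the nilpotent cones. The sheaf $H^i(M)$ is supported on orbits of codimension at least $2i$. Hence $R^jp_*$ of its pull-back is supported in codimension at least $2i+2j$. This proves right $t$-exactness.

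The relative dualizing complex of $p$ is trivial up to a shift of degree, and $G$ and $G'$ have the same rank. So the functor commutes with $\mathbb D$ up to a shift of degree. This proves left $t$-exactness. ∎

For a quiver, take $G'=G_{v_1}\times G_{v_2}$. Then $U'$ is the super tensor product of the two Clifford algebras, with parity given by degree. External product preserves the support condition and commutes with $\mathbb D$, so it preserves perversity. We obtain an exact bifunctor
$$X_1*X_2=\mathrm{Ind}(X_1\boxtimes X_2).$$

The filtration above, the Koszul resolution of $G\times_P\mathfrak p$ in $G/P\times\mathfrak g$, and localization on $G/P$ give
$$\operatorname{ch}\mathrm{Ind}\,X=\sum_{w\in W/W'}w\Big(\operatorname{ch}X\prod_{\alpha\in\mathfrak u}\frac{1-q^2e^\alpha}{1-e^\alpha}\prod_{\beta\in\mathbb V/\mathbb V^{\ge0}}(1+qt^{\pm1}e^\beta)\Big).$$
Here $W'$ is the Weyl group of $G'$, and the exponent of $t$ is the height of $\beta$. For a quiver this is (1.1).

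### 4.3. The main theorems

**Theorem 4.3.** *Theorem A holds.*

*Proof.* Part (1) is Proposition 4.1. For (3), the object $L_\lambda*L_\mu$ lies in $\mathsf A$, and its character is the sum of the characters of its composition factors.

For (2), Proposition 3.1 identifies $K_0(D^b(U\text{-mod}))$ with $\mathcal P_v$, and $\operatorname{ch}$ with $\Theta$ up to a unit. For any $X$, the complex $X\otimes^L_SS_1$ lies in $\mathsf D$ and has class $\prod_i(1-q^{\deg c_i})[X]$. So the classes of the $L_\lambda$ span $\mathbb Q(q)\otimes\mathcal P_v$. Their images under $\Theta$ are linearly independent. ∎

**Theorem 4.4.** *Theorem B holds with $\mathcal E_\lambda=\mathsf K(L_\lambda)$.*

*Proof.* The $t$-structure and part (1) have been established. By Proposition 3.4 and Schur's lemma, the right side of (3.1) for $X=L_\lambda$, $Y=L_\mu$ vanishes unless $0\le m+i\le m$. For $m=0$ only the identity remains. This proves (2).

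Let $V$ be irreducible, regarded as a sheaf at $0\in\mathcal N$. Then $M=V[-\nu]\langle-\nu\rangle$ is simple perverse and $\overline M\cong M$, so $\deg M=0$. The map $\phi_N$ vanishes on $N\otimes M$, so $L(M)=M$. By Proposition 3.1, $\mathsf K(M)$ is a twist of $V\otimes\mathcal O_Z$.

Apply (2) to $V\otimes\mathcal O_Z$ and $\mathcal E_\lambda$, in both orders and for all $V$. Since $Z$ is affine and $G$ is reductive, both $\mathcal E_\lambda$ and $R\mathcal Hom(\mathcal E_\lambda,\mathcal O_Z)$ lie in non-positive cohomological degrees. On a smooth scheme, a bounded complex with these two properties is a vector bundle in degree zero. ∎

In particular, for a framed quiver every $\mathcal E_\lambda$ descends to a vector bundle on each smooth Nakajima quiver variety.

**Example 4.5.** Let $Q$ be the Jordan quiver. For $v=1$ we have $C_{(n)}=(1-q^2)z^n$. For $v=2$, put $u=z_1/z_2$. Then
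$$C_{(1,-1)}=(1-q^2)^2\big(q(u+u^{-1})-q^{-1}-q^3\big),$$
$$C_{(0,0)}=(1-q^2)(1-q^4)(1+qt)(1+q^{-1}t)+t\,C_{(1,-1)}.$$
Formula (1.1) gives
$$C_{(1)}*C_{(-1)}=q\,C_{(1,-1)}+qt^{-1}C_{(0,0)}.$$
The first term is the class of a twist of $\mathcal O_Z$. The next section finds such a summand for every $G$.

## 5. The commuting scheme

In this section $N=\mathfrak g$, so $Z$ is the derived zero fibre of the commutator map $\mathfrak g^2\to\mathfrak g$. Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak b$, with torus $T_0$.

On $G\times_B\mathfrak b^2$ the commutator is a section of the vector bundle with fibre $\mathfrak b$, and also of its subbundle with fibre $\mathfrak n$. Let $\widetilde Z$ and $\widetilde Z'$ be the two derived zero loci. There is a proper map $\pi:\widetilde Z\to Z$. For $G=GL_n$, the complex $\pi_*\mathcal O_{\widetilde Z}$ is the $n$-fold Hall product of the structure sheaf in dimension one.

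**Theorem 5.1** (Ginzburg [Gi, Theorems 1.3.4 and 1.6.1]). *The cohomology of $\mathcal O_{\widetilde Z'}$ is concentrated in degree zero. The algebra $\mathcal R=H^0(\widetilde Z',\mathcal O)$ is the coordinate ring of the normalized isospectral commuting variety. It is a normal Cohen–Macaulay domain of dimension $\dim G+r$, finite as a module over $\mathbb C[\mathfrak g^2]$.*

**Theorem 5.2.** *The map $\mathcal O_Z\to\pi_*\mathcal O_{\widetilde Z}$ has a retraction. Consequently $H^{-j}(\mathcal O_Z)$ is a direct summand of $\Lambda^j\mathfrak t^*\otimes\mathcal R$ as a $\mathbb C[\mathfrak g^2]$-module, and Theorem C holds.*

*Proof.* The derived zero locus of a section of a bundle $E$ on a smooth variety $Y$ has dualizing complex $\omega_Y\otimes\det E\,[\dim Y-\operatorname{rk}E]$.

For $Z$ this is $\mathcal O_Z[\dim G]$. For $\widetilde Z$ the shift is again $\dim G$. The line bundle is attached to the character
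$$\det(\mathfrak g/\mathfrak b)^{-1}\otimes(\det\mathfrak b)^{-2}\otimes\det\mathfrak b$$
of $B$, which is trivial. Both trivializations have weight zero for the scaling of $(x,y)$, since the equations are quadratic and half as numerous as the linear variables.

Hence $\pi^!\mathcal O_Z\cong\mathcal O_{\widetilde Z}$, and Grothendieck duality gives a trace map
$$\mathrm{tr}:\pi_*\mathcal O_{\widetilde Z}\to\mathcal O_Z.$$
Its composite with $\mathcal O_Z\to\pi_*\mathcal O_{\widetilde Z}$ is an element of $H^0(\mathcal O_Z)$ of weight zero, hence a constant $c$. We show that $c\ne0$.

Let $Z^\circ\subset Z$ be the open set where some linear combination of $x$ and $y$ is regular semisimple. The relative tangent complex of $\pi$ at $(\mathfrak b,x,y)$ is the Koszul complex of the commuting operators $\operatorname{ad}x$ and $\operatorname{ad}y$ on $\mathfrak g/\mathfrak b$. It is acyclic over $Z^\circ$. So $\pi$ is finite étale of degree $|W|$ there.

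The reduced preimage of $Z^\circ$ is $G/T_0\times(\mathfrak t^2)^\circ$. Here $(\mathfrak t^2)^\circ$ is obtained by removing the subspaces $\alpha(x)=\alpha(y)=0$, which have codimension two. This variety has only constant units.

Over $Z^\circ$, our isomorphism $\pi^!\mathcal O_Z\cong\mathcal O_{\widetilde Z}$ differs from the canonical one for an étale map by a unit. That unit takes a single value $u\ne0$. Summing over a fibre gives $c=|W|u\neq0$. Thus $c^{-1}\mathrm{tr}$ is a retraction.

Next, $\mathfrak t^*=(\mathfrak b/\mathfrak n)^*$ is a trivial $B$-submodule of $\mathfrak b^*$, and the Koszul differential of $\widetilde Z$ vanishes on it. The powers of the ideal that it generates filter $\mathcal O_{\widetilde Z}$ with quotients $\Lambda^j\mathfrak t^*\otimes\mathcal O_{\widetilde Z'}[j]$.

By Theorem 5.1, the $j$-th quotient has cohomology only in degree $-j$. The connecting maps vanish, because the deeper steps of the filtration have cohomology in lower degrees. Therefore
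$$H^{-j}(\widetilde Z,\mathcal O)\cong\Lambda^j\mathfrak t^*\otimes\mathcal R.$$

It follows that each $H^{-j}(\mathcal O_Z)$ is a summand of a Cohen–Macaulay module of dimension $\dim G+r$. For $j=0$, the coordinate ring of the commuting scheme is a subring of the normal domain $\mathcal R$, and a direct summand of $\mathcal R$ as a module. Hence it is a normal Cohen–Macaulay domain. ∎

## Appendix A. A weight estimate for nearby cycles

We keep the notation of §2.2. Let $F$ be an Iwahori-equivariant perverse sheaf on $\mathrm{Fl}$, pure of weight $w$. Put $\mathcal H=\mathcal Z(V)^{*k}*F$. Let $\phi_j$ be the logarithm of monodromy of the $j$-th factor, and put $\phi_J=\prod_{j\in J}\phi_j$.

**Theorem A.1.** *The subquotient $\ker\phi_{[k]}\big/\sum_j\ker\phi_{[k]\setminus\{j\}}$ of $\mathcal H$ has weights at most $w+k-1$.*

*Proof.* Let $\Psi$ and $\Phi$ be the unipotent nearby and vanishing cycles along a function, normalized to be $t$-exact, and let $\iota$ be the inclusion of its zero locus. For a perverse sheaf there is an exact sequence
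$$0\to{}^pH^{-1}\iota^*\to\Psi\xrightarrow{\ \mathrm{can}\ }\Phi\to{}^pH^0\iota^*\to0.\tag{A.1}$$
There is also a map $\mathrm{var}:\Phi\to\Psi(-1)$ with kernel ${}^pH^0\iota^!$. The composite $\mathrm{var}\circ\mathrm{can}$ is the logarithm of monodromy.

*Step 1: a pure sheaf over $\mathbb A^k$.* Let $\mathcal G$ be the group scheme over $\mathbb A^1$ which is the dual group away from $0$ and the Iwahori group at $0$. Its global affine Grassmannian has special fibre $\mathrm{Fl}$ [Ga, Zh]. Let $\mathbf P_V$ be the intermediate extension to it of the Satake sheaf of $V$ over $\mathbb A^1\setminus0$, shifted to be perverse. It is pure of weight 1, and $\Psi\mathbf P_V=\mathcal Z(V)$.

Let $Y$ classify points $(x_1,\dots,x_k)\in\mathbb A^k$ together with chains of $k+1$ modifications of the trivial $\mathcal G$-torsor, at $x_1,\dots,x_k$ and $0$. Forgetting the intermediate torsors is an ind-proper map $m:Y\to\mathcal X$ over $\mathbb A^k$. It is an isomorphism over the set $\mathbb A^\circ$ where the $x_i$ are distinct and nonzero.

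On $Y$ we have the twisted product $\mathbf P$ of $k$ copies of $\mathbf P_V$ with $F$. Locally in the smooth topology it is an external product, so it is pure of weight $w+k$.

Let $\mathbf F$ be the intermediate extension of $(m_*\mathbf P)|_{\mathbb A^\circ}$. It is pure of weight $w+k$. By the decomposition theorem [BBD], it is geometrically a direct summand of $m_*\mathbf P$.

For $J\subset[k]$, let $\Gamma_J$ be the composite functor which applies, for $i=1,\dots,k$ in order, $\Phi$ along $x_i$ if $i\in J$ and $\Psi$ along $x_i$ otherwise. These functors commute with proper push-forward and smooth pull-back, and act factor by factor on external products. Hence $\Gamma_\varnothing m_*\mathbf P=\mathcal H$, with monodromy logarithms $\phi_i$.

The functor $\Gamma_\varnothing$ kills complexes supported over $x_i=0$. It also kills those supported over $x_i=x_j$ with $i<j$, because after the $i$-th step they are supported over $x_j=0$. So it depends only on the restriction to $\mathbb A^\circ$, and $\Gamma_\varnothing\mathbf F=\mathcal H$.

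*Step 2: $\Gamma_J\mathbf F=\mathcal H/\ker\phi_J$.* Fix $i$. Let $\Gamma'$ be any composite of $\Psi$'s and $\Phi$'s along $x_1,\dots,x_{i-1}$. Let $\iota$ and $u$ be the inclusions of $\{x_i=0\}$ and of its complement.

The functor $\iota^*\Gamma'u_!u^*$ kills an external product. Hence it kills $\mathbf P$, then $m_*\mathbf P$, and then its summand $\mathbf F$. It follows that
$$\iota^*\Gamma'\mathbf F\cong\iota^*\Gamma'\iota_*\iota^*\mathbf F.$$
Since $\mathbf F$ is an intermediate extension, $\iota^*\mathbf F$ lies in negative perverse degrees. Thus ${}^pH^0\iota^*\Gamma'\mathbf F=0$. The same argument with $\iota^!\Gamma'u_*u^*$ gives ${}^pH^0\iota^!\Gamma'\mathbf F=0$.

The remaining functors are exact. So for $i\notin J$, the map $\mathrm{can}_i:\Gamma_J\mathbf F\to\Gamma_{J\cup\{i\}}\mathbf F$ is surjective, and the corresponding map $\mathrm{var}_i$ is injective. The maps for different $i$ commute by naturality. Therefore the surjection $\mathcal H\to\Gamma_J\mathbf F$ has kernel $\ker\phi_J$.

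*Step 3: weights.* Let $\iota_j$ be the inclusion of $\{x_j=0\}$. Put
$$\mathbf K_1={}^pH^{-1}\iota_1^*\mathbf F,\qquad \mathbf K_j={}^pH^0\iota_j^*\mathbf K_{j-1}\quad(2\le j\le k).$$
Pull-back does not raise weights, so $\mathbf K_1$ has weights at most $w+k-1$. The same holds for its successive quotients $\mathbf K_j$.

By (A.1) and exactness, $\mathbf K_k$ is obtained by applying $\Phi$ along $x_2,\dots,x_k$ to $\mathbf K_1$ and dividing by the images of $\mathrm{can}_2,\dots,\mathrm{can}_k$. By Step 2, the object being divided is
$$\ker\big(\Gamma_{[k]\setminus\{1\}}\mathbf F\to\Gamma_{[k]}\mathbf F\big)=\ker\phi_{[k]}\big/\ker\phi_{[k]\setminus\{1\}},$$
and the image of $\mathrm{can}_j$ in it is the image of $\ker\phi_{[k]\setminus\{j\}}$. So $\mathbf K_k$ is the subquotient in the statement. ∎
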